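# Optimistic Learning with Sampled Newton Predictions: Breaking the $1/T$ Running-Time Barrier in Zero-Sum Games

Claude

*Autonomous unpublished manuscript*

## Abstract

Scalable algorithms for zero-sum games spend one pass over the payoff matrix per iteration, and their best worst-case rate has been $T^{-1}$ since 2004. For an input of size $N$, this means time $\tilde O(N/\epsilon)$ to reach duality gap $\epsilon$. Recent work brought regret matching up to this rate. Other recent work showed that $\tilde O(\epsilon^{-2/3})$ matrix-vector products suffice, but left open whether time, memory or parallel depth can be saved as well.

We show that all three can. We give a randomized variant of optimistic multiplicative weights that solves every matrix game in time $\tilde O(N\epsilon^{-2/3}+N^{3/4}\epsilon^{-1})$, with working memory linear in the number of actions. For $N\ge\epsilon^{-4/3}$, this is a rate of $T^{-3/2}$ with nearly linear-time iterations. Combined with an interior-point method for small inputs, it gives time $\tilde O(N\epsilon^{-6/7})$ for all $N$ and $\epsilon$. The algorithm computes its predictions by Newton's method, and preconditions the Newton systems with a small subgame sampled from the current strategies.

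The method extends to zero-sum extensive-form games with perfect recall. For a tree with $N$ nodes, polylogarithmic depth and set $\mathcal V$ of reduced pure strategy profiles, it runs in time $\tilde O((N\epsilon^{-2/3}+\epsilon^{-2})\log|\mathcal V|)$, with no assumption on the equilibria.

## 1 Introduction

Large zero-sum games are solved by iterative methods whose iterations cost about as much as reading the game once. Mirror prox [Nemirovski, 2004], the excessive gap technique [Nesterov, 2005] and optimistic learning [Rakhlin and Sridharan, 2013] reach duality gap $\tilde O(T^{-1})$ after $T$ such iterations. Regret matching, the usual choice in practice, long lacked this guarantee. Zhang, Anagnostides and Sandholm [2025] obtained it for a scale-invariant variant. They regard $T^{-1}$ as the optimal rate, in view of the lower bound of Daskalakis et al. [2015] for uniformly averaged no-regret play.

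For someone who wants to solve a game, however, the relevant resource is running time. Is $T^{-1}$ the best rate achievable with iterations of this cost?

Karmarkar, O'Carroll and Sidford [2025, 2026] showed that $T^{-1}$ is not optimal if only matrix-vector products are counted: $\tilde O(\epsilon^{-2/3})$ products suffice. That exponent is tight for deterministic [Kornowski and Shamir, 2024] and randomized [Wu and Fang, 2026] algorithms. Their method stores a model of the payoff matrix and does extensive computation with it between products. They leave improvements in running time, memory and parallel depth as future work. To our knowledge, the best running time for general sparse games has remained $\tilde O(N/\epsilon)$.

### 1.1 Our results

We break this barrier. Let $A\in[-1,1]^{m\times n}$, and let $N=\mathrm{nnz}(A)+m+n$, where $\mathrm{nnz}$ counts nonzero entries. Our algorithm, *sampled-Newton optimistic multiplicative weights* (`SN-OMWU`), finds an $\epsilon$-equilibrium with high probability using

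- $\tilde O(\epsilon^{-2/3})$ matrix-vector products,
- $\tilde O(\epsilon^{-2})$ reads of individual entries,
- $\tilde O((m+n)\epsilon^{-2/3}+\epsilon^{-2})$ further time, and
- $O(m+n)$ words of working memory (Theorem 5.2).

Trading products against reads gives the last row below (Corollary 5.3).

| Method | Time, up to logarithmic factors |
|---|---|
| Mirror prox, excessive gap, optimistic learning | $N/\epsilon$ |
| Sampling [Grigoriadis and Khachiyan, 1995] | $(m+n)/\epsilon^2$ |
| Variance reduction [Carmon et al., 2019] | $N+\sqrt{N(m+n)}/\epsilon$ |
| Ball method, $m\ge n$, one player [Carmon et al., 2024] | $mn+m(n/\epsilon)^{2/3}+n/\epsilon^2$ |
| Interior point [van den Brand et al., 2021] | $mn+\min\{m,n\}^{5/2}$ |
| **This paper** | $N\epsilon^{-2/3}+N^{3/4}/\epsilon$ |

Consider, for example, $n\times n$ games with $O(n)$ nonzero entries and $n\ge\epsilon^{-4/3}$. Every earlier bound in the table is at least $n/\epsilon$, and ours is $n\epsilon^{-2/3}$. For dense matrices, variance reduction remains at least as fast as our method.

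We also obtain time $\tilde O(N\epsilon^{-6/7})$ with no condition relating $N$ and $\epsilon$ (Corollary 5.4), and parallel depth $\tilde O(\epsilon^{-2/3})$ (Corollary 5.5).

Our second main result concerns extensive-form games. Methods based on dilated entropy need $O(\log|\mathcal V|/\epsilon)$ passes over the tree [Farina et al., 2022; Fan et al., 2024]. For large trees of polylogarithmic depth, we reduce the total work to that of $\tilde O(\epsilon^{-2/3}\log|\mathcal V|)$ passes (Theorem 6.2).

The algorithm is a centralized solver. Its predictions use the payoff matrix and its averaging is non-uniform, so lower bounds for uncoupled no-regret dynamics do not apply to it.

### 1.2 Further related work

The closest work is that of Karmarkar et al. [2025, 2026], from which we take three ideas:

- a proximal-point outer loop with long steps;
- a bisection search that keeps each subproblem stable;
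- a bound on the Frobenius norm of the locally rescaled payoff matrix.

The first two have roots in Monteiro and Svaiter [2012] and in ball acceleration [Carmon et al., 2020a]. Our inner loop is different. It learns no model of the matrix, and it solves each subproblem by sampling, in nearly linear time. It is also an unconstrained Newton iteration, which allows the extension to game trees.

Our linear solver is assembled from known parts: length-squared sampling [Frieze et al., 2004], multi-level sketched preconditioning [Dereziński et al., 2025] and variance reduction [Johnson and Zhang, 2013]. We give a full proof because we need specific bounds on access and memory.

Asi et al. [2021] minimize a maximum of $n$ functions over a Euclidean domain with $\tilde O(n\epsilon^{-2/3}+\epsilon^{-2})$ evaluations. There, each evaluation reads a whole row. The coordinate methods of Carmon et al. [2020b] are faster than ours when all rows and columns have small Euclidean norm, which we do not assume.

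Exact predictions give the conceptual prox method of Nemirovski [2004], also known as clairvoyant multiplicative weights [Piliouras et al., 2022]. We use the negative term of an RVU bound [Syrgkanis et al., 2015] to control the squared path length, as do Anagnostides et al. [2022] and Zhang et al. [2025]. Follow-ups to the latter paper treat scale-invariant $T^{-1}$ rates [Tsuchiya et al., 2026], single-call and alternating updates [Sullins and Kash, 2026; Nguyen et al., 2026], and instance-dependent linear rates [Li and Huang, 2026].

## 2 Background

We consider the game $\max_{x\in\mathcal X}\min_{y\in\mathcal Y}x^\top Ay$. Here $\mathcal X$ and $\mathcal Y$ are convex hulls of finite sets of pure strategies, and $|x^\top Ay|\le1$ on $\mathcal X\times\mathcal Y$. An *$\epsilon$-equilibrium* is a pair $(x,y)$ whose duality gap $\max_{x'}x'^\top Ay-\min_{y'}x^\top Ay'$ is at most $\epsilon$. We assume $\epsilon\in(0,1]$.

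We count real arithmetic operations, including $\exp$, $\log$ and square roots. "With high probability" means with probability at least $1-\beta$ for a prescribed $\beta$. The notation $\tilde O$ hides factors polylogarithmic in the input size, $1/\epsilon$ and $1/\beta$.

**Skew-symmetric form.** Let $\mathcal V\subset\mathbb R^d$ be the set of pure strategy profiles, and let $\Gamma=\max\{1,\log|\mathcal V|\}$. Define
$$S=\frac12\begin{pmatrix}0&A\\-A^\top&0\end{pmatrix},\qquad \mathrm{gap}(w)=\max_{v\in\mathcal V}\langle v,Sw\rangle,\qquad \|a\|_{\mathcal V}=\max_{v\in\mathcal V}|\langle v,a\rangle|.$$
For $w\in\mathcal X\times\mathcal Y$, we have $\langle w,Sw\rangle=0$ and $\|Sw\|_{\mathcal V}\le1$. The duality gap of $w$ equals $2\,\mathrm{gap}(w)$, which is nonnegative.

**Multiplicative weights.** For $\theta\in\mathbb R^d$, let
$$\Psi(\theta)=\log\sum_{v\in\mathcal V}e^{\langle\theta,v\rangle},\qquad \mu_\theta(v)=e^{\langle\theta,v\rangle-\Psi(\theta)}.$$
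The distribution $\mu_\theta$ has mean $z(\theta)=\nabla\Psi(\theta)$ and covariance $J(\theta)=\nabla^2\Psi(\theta)$. We measure movement by the Hellinger distance
$$\mathsf H(\theta,\theta')=\|\sqrt{\mu_\theta}-\sqrt{\mu_{\theta'}}\|_2.$$
For a positive semidefinite matrix $M$, write $\|a\|_M=\sqrt{a^\top Ma}$. Thus $\|a\|_{J(\theta)}$ is the standard deviation of $\langle a,v\rangle$ under $\mu_\theta$, and it is at most $\|a\|_{\mathcal V}$.

The following elementary facts are proved in Appendix B.

**Fact 2.1.** *For all $\theta,\theta',a\in\mathbb R^d$:*

*(a) $|\langle a,z(\theta)-z(\theta')\rangle|\le2\|a\|_{\mathcal V}\,\mathsf H(\theta,\theta')$. In particular, $\|S(z(\theta)-z(\theta'))\|_{\mathcal V}\le2\mathsf H(\theta,\theta')$.*

*(b) $\mathsf H(\theta,\theta')^2\le\mathrm{KL}(\mu_\theta\|\mu_{\theta'})$ and $\mathsf H(\theta,\theta')\le\frac12\|\theta-\theta'\|_{\mathcal V}$.*

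*(c) If $\|\theta-\theta'\|_{\mathcal V}\le r$, then $e^{-2r}J(\theta')\preceq J(\theta)\preceq e^{2r}J(\theta')$.*

*(d) If $LL^\top=J(\theta)$, then $\|SL\xi\|_{\mathcal V}\le\|\xi\|_2$ for all $\xi$, and $\|L^\top SL\|_F\le1$.*

## 3 A long-step variant of optimistic multiplicative weights

Optimistic multiplicative weights keeps a cumulative utility vector $\theta$ and plays $w=z(\theta+a)$. The vector $a$ is a prediction of the coming weighted utility $\lambda Sw$. With the usual prediction, the analysis permits only a step size $\lambda=O(1)$. We compute much better predictions and take steps as large as $\eta$.

Throughout, fix
$$1\le\eta\le\epsilon^{-1/3},\qquad\delta=\frac{\epsilon}{1000\,\eta}.$$

**Definition 3.1.** A prediction $a$ is *consistent* for $(\theta,\lambda)$ if $\|\lambda Sz(\theta+a)-a\|_{\mathcal V}\le\delta$. It is *exact* if $a=\lambda Sz(\theta+a)$.

An exact prediction exists by Brouwer's theorem, applied to the map $w\mapsto z(\theta+\lambda Sw)$.

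The algorithm uses a routine $\mathrm{Solve}(K,b)$ for skew-symmetric $K$, which we implement in Section 5. A call to it is *accurate* if its output $\xi$ satisfies
$$\|\xi-(I-K)^{-1}b\|_2\le\frac{\|b\|_2}{8\eta^3}.$$

> **Algorithm 1: `SN-OMWU`**
>
> **function** $\mathrm{Predict}(\theta,w,\lambda)$
> 1. Set $a\leftarrow\lambda Sw$. Fix $L$ with $LL^\top=J(\theta+a)$, and let $K=\lambda L^\top SL$.
> 2. Repeat $\lceil\log_2(\eta/\delta)\rceil$ times:
>    - $\rho\leftarrow\lambda Sz(\theta+a)-a$;
>    - $\xi\leftarrow\mathrm{Solve}(K,L^\top\rho)$;
>    - $a\leftarrow a+\rho+\lambda SL\xi$.
> 3. Return $a$ if it is consistent for $(\theta,\lambda)$. Otherwise fail.
>
> **main loop.** Set $\theta_0=0$, $w_0=z(0)$ and $\lambda_0=1/80$. For $t=1,2,\dots$:
> 1. Set $\bar\lambda=\min\{\eta,2\lambda_{t-1}\}$. If $\mathrm{Predict}(\theta_{t-1},w_{t-1},\bar\lambda)$ returns $a$, set $(\lambda_t,a_t)=(\bar\lambda,a)$.
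> 2. Otherwise the round is *short*. Bisect $[0,\bar\lambda]$, calling $\mathrm{Predict}(\theta_{t-1},w_{t-1},\cdot)$ at each midpoint. A success moves the left endpoint and a failure moves the right endpoint. Stop when the interval has length at most $\delta$. Let $\lambda_t$ be the left endpoint and $a_t$ its prediction, with $a_t=0$ if $\lambda_t=0$.
> 3. Set $w_t=z(\theta_{t-1}+a_t)$ and $\theta_t=\theta_{t-1}+\lambda_tSw_t$.
> 4. If $\Lambda_t:=\sum_{s=1}^t\lambda_s\ge4\Gamma/\epsilon$, output $\bar w_t:=\sum_{s=1}^t\lambda_sw_s/\Lambda_t$.

Write $D_t=\mathsf H(\theta_t,\theta_{t-1})$. Every $a_t$ is consistent for $(\theta_{t-1},\lambda_t)$, whatever Solve returns. By Fact 2.1(b),
$$\mathsf H(\theta_t,\ \theta_{t-1}+a_t)\le\delta/2.\tag{1}$$

### 3.1 An RVU-type bound for `SN-OMWU`

Since the predictions are consistent, the misprediction term of the usual RVU bound is negligible.

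**Theorem 3.2** (RVU-type bound). *After any $T$ rounds,*
$$\Lambda_T\,\mathrm{gap}(\bar w_T)\le\Gamma+\delta\Lambda_T-\sum_{t=1}^TD_t^2.$$
*Consequently $\sum_tD_t^2\le2\Gamma$ throughout the run, and any output is an $\epsilon$-equilibrium.*

*Proof.* By the definition of $\mu_\theta$,
$$\mathrm{KL}(\mu_{\theta_t}\|\mu_{\theta_{t-1}})=\langle\lambda_tSw_t,z(\theta_t)\rangle-\Psi(\theta_t)+\Psi(\theta_{t-1}).$$
Skew-symmetry, Fact 2.1(a) and (1) give
$$\langle Sw_t,z(\theta_t)\rangle=\langle Sw_t,z(\theta_t)-w_t\rangle\le\delta.$$
Hence $\Psi(\theta_t)\le\Psi(\theta_{t-1})+\delta\lambda_t-D_t^2$, by Fact 2.1(b). Sum over $t$, and use $\Psi(0)\le\Gamma$ and
$$\Psi(\theta_T)\ge\max_v\langle v,\theta_T\rangle=\Lambda_T\,\mathrm{gap}(\bar w_T).$$
This proves the inequality.

Throughout the run $\Lambda_T\le4\Gamma/\epsilon+\eta$, so $\delta\Lambda_T\le\Gamma$. As the gap is nonnegative, $\sum_tD_t^2\le2\Gamma$. At termination, $\mathrm{gap}(\bar w_T)\le\epsilon/4+\delta\le\epsilon/2$. ∎

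### 3.2 Convergence of the prediction step

It remains to show that few rounds are short. We first give a condition under which Predict succeeds. It involves two norms. The norm $\|\cdot\|_{\mathcal V}$ keeps the covariance stable, and the iteration contracts in the norm $\|\cdot\|_J$.

**Lemma 3.3.** *Let $0<\lambda\le\eta$, and let $a^*$ be exact for $(\theta,\lambda)$. Put $a^0=\lambda Sw$, $J=J(\theta+a^0)$ and*
$$\Phi(e)=\max\{\|e\|_{\mathcal V},\ \lambda\|e\|_J\}.$$
*If $\Phi(a^0-a^*)\le1/20$ and the calls to Solve are accurate, then $\mathrm{Predict}(\theta,w,\lambda)$ succeeds.*

*Proof.* Suppose the current iterate $a$ has error $e=a-a^*$ with $\Phi(e)\le1/20$. We show that one iteration at least halves $\Phi(e)$.

By Fact 2.1(a) and (b), the residual $\rho=\lambda S(z(\theta+a)-z(\theta+a^*))-e$ satisfies
$$\|\rho\|_{\mathcal V}\le(1+\lambda)\|e\|_{\mathcal V}\le2\eta\,\Phi(e).\tag{2}$$
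We can also write $\rho=\lambda S\bar Je-e$, where $\bar J=\int_0^1J(\theta+a^*+se)\,ds$.

The segment from $a^*$ to $a$ lies within distance $1/10$ of $a^0$ in $\|\cdot\|_{\mathcal V}$. Since $e^{1/5}<5/4$, Fact 2.1(c) gives $-J/4\preceq\bar J-J\preceq J/4$. Therefore $\bar J=L(I+E)L^\top$ for a symmetric $E$ with $\|E\|_2\le1/4$.

Let $\zeta=L^\top e$, so that $\|\zeta\|_2=\|e\|_J$. Then
$$e+\rho=\lambda SL(I+E)\zeta,\qquad L^\top\rho=-(I-K)\zeta+KE\zeta.$$
An exact solve would return $\xi=-\zeta+(I-K)^{-1}KE\zeta$. The new error would then be
$$e'=e+\rho+\lambda SL\xi=\lambda SL(I-K)^{-1}E\zeta,\qquad\text{with}\qquad L^\top e'=K(I-K)^{-1}E\zeta.$$
Skew-symmetry gives $\|(I-K)u\|_2^2=\|u\|_2^2+\|Ku\|_2^2$. So both $(I-K)^{-1}$ and $K(I-K)^{-1}$ have norm at most one. With Fact 2.1(d), we obtain
$$\Phi(e')\le\lambda\|\zeta\|_2/4\le\Phi(e)/4.$$

An accurate solve adds a term $\lambda SLu$ to $e'$. By (2),
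$$\|u\|_2\le\frac{\|\rho\|_J}{8\eta^3}\le\frac{\Phi(e)}{4\eta^2}.$$
By Fact 2.1(d), $\Phi(\lambda SLu)\le\eta^2\|u\|_2\le\Phi(e)/4$. Thus $\Phi$ at least halves.

After all iterations, $\Phi(e)\le\delta/(20\eta)$. By (2), the final prediction is consistent. ∎

The next lemma shows that this condition holds whenever play moves slowly. The starting point $a^0$ is a multiple of the previous increment of $\theta$, so its error is a combination of two log-likelihood ratios.

**Lemma 3.4.** *Consider a call $\mathrm{Predict}(\theta_{t-1},w_{t-1},\lambda)$ made in round $t$. Let $a^*$ be exact for $(\theta_{t-1},\lambda)$, and put $D^*=\mathsf H(\theta_{t-1}+a^*,\theta_{t-1})$. Then $\Phi(a^0-a^*)\le1/20$ in each of the following cases:*

*(i) $\lambda\le1/40$;*

*(ii) $t\ge2$ and $D^*+D_{t-1}\le1/(200\eta)$.*

*Proof.* Let $e=a^0-a^*=\lambda S(w_{t-1}-z(\theta_{t-1}+a^*))$. In case (i), $\Phi(e)=\|e\|_{\mathcal V}\le2\lambda\le1/20$.

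In case (ii), Fact 2.1(a) and (1) give
$$\|e\|_{\mathcal V}\le2\lambda(D^*+\delta/2)\le1/50.$$

To bound $\|e\|_J$, write $\nu=\mu_{\theta_{t-1}+a^*}$, $\mu=\mu_{\theta_{t-1}}$ and $\mu'=\mu_{\theta_{t-2}}$. We have $a^0=\kappa(\theta_{t-1}-\theta_{t-2})$ with $\kappa=\lambda/\lambda_{t-1}\le2$. Hence
$$f(v):=\langle e,v\rangle=\kappa\log\frac{\mu(v)}{\mu'(v)}-\log\frac{\nu(v)}{\mu(v)}+\text{const}.$$
Define $\varphi(s)=\min\{1,|\log s|\}$ and $g=\varphi(\nu/\mu)+2\varphi(\mu/\mu')$. Since $|f(v)-f(v')|\le1$, the last display implies $|f(v)-f(v')|\le g(v)+g(v')$. Taking $v,v'$ independent with law $\nu$,
$$\mathrm{Var}_\nu f=\tfrac12\mathbb E(f(v)-f(v'))^2\le2\|g\sqrt\nu\|_2^2.$$

For all $s>0$, we have $\varphi(s)\le3|1-s^{-1/2}|$. Therefore $\|\varphi(\nu/\mu)\sqrt\nu\|_2\le3D^*$. Using also $\varphi\le1$,
$$\|\varphi(\mu/\mu')\sqrt\nu\|_2\le\|\varphi(\mu/\mu')\sqrt\mu\|_2+D^*\le3D_{t-1}+D^*.$$
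Together these give $\|g\sqrt\nu\|_2\le6(D^*+D_{t-1})$.

Finally, Fact 2.1(c) transfers the variance bound from $\nu$ to $\mu_{\theta_{t-1}+a^0}$:
$$\lambda\|e\|_J\le\eta\cdot e^{1/50}\cdot6\sqrt2\,(D^*+D_{t-1})\le\frac9{200}<\frac1{20}.\qquad∎$$

### 3.3 Counting the rounds

A failed call certifies that a certain *exact* step, or the previous step, is large. The next lemma transfers this conclusion to the step actually taken.

**Lemma 3.5.** *If $a$ is consistent for $(\theta,\lambda)$ and $a^*$ is exact for $(\theta,\lambda')$, then*
$$\mathsf H(\theta+a,\theta+a^*)\le|\lambda-\lambda'|+\delta.$$

*Proof.* Let $\mathsf H$ denote this distance, and let $w=z(\theta+a)$ and $w^*=z(\theta+a^*)$. Write
$$a-a^*=\lambda S(w-w^*)+u,\qquad\|u\|_{\mathcal V}\le|\lambda-\lambda'|+\delta.$$
The KL divergences between the two distributions, taken in both directions, sum to $\langle a-a^*,w-w^*\rangle$. By skew-symmetry this equals $\langle u,w-w^*\rangle$. Fact 2.1(a) and (b) now give $2\mathsf H^2\le2\|u\|_{\mathcal V}\mathsf H$. ∎

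**Theorem 3.6** (Number of rounds). *As long as the calls to Solve are accurate, Algorithm 1 runs for at most*
$$O\!\left(\Gamma\eta^2\log(2\eta)+\frac{\Gamma}{\eta\epsilon}\right)=\tilde O\!\left(\frac{\Gamma}{\eta\epsilon}\right)$$
*rounds. Each round makes $O(\log^2(2/\epsilon))$ calls to Solve.*

*Proof.* By Lemmas 3.3 and 3.4(i), Predict fails only when $\lambda>1/40$. So round 1 is not short, and every short round has $\lambda_t\ge1/40-\delta$. By induction, $\lambda_t\ge1/80$ for all $t$.

Consider a short round $t$, and let $\lambda'$ be the final right endpoint of its bisection. Predict failed at $\lambda'$. Lemmas 3.3 and 3.4(ii) therefore give $D^*+D_{t-1}>1/(200\eta)$, where $D^*$ is defined using $\lambda'$. Lemma 3.5 and (1) give $D_t\ge D^*-5\delta/2$. Thus
$$D_t+D_{t-1}\ge\frac1{400\eta}.$$
Since $\sum_tD_t^2\le2\Gamma$ by Theorem 3.2, there are $O(\Gamma\eta^2)$ short rounds.

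At most $4\Gamma/(\eta\epsilon)+1$ rounds have $\lambda_t=\eta$. Every remaining round doubles the step size. A maximal run of doubling rounds has length at most $\log_2(80\eta)$, and it begins at round 1 or just after a short round. This proves the first bound. The second follows from $\eta^3\le1/\epsilon$.

Each round calls Predict $O(\log(\eta/\delta))$ times, and each of these calls uses Solve $O(\log(\eta/\delta))$ times. ∎

In what follows, we stop the algorithm if it exceeds this number of rounds. Each call to Solve uses fresh randomness. Its failure probability is set small enough for a union bound over all calls, which costs only polylogarithmic factors.

## 4 Discussion: why a sampled subgame suffices

This section gives intuition only, and no proof depends on it.

The exponent $2/3$ balances two counts. With step size $\eta$, about $1/(\eta\epsilon)$ full rounds are needed. Newton's method tolerates a movement of $1/\eta$ per round, and the squared movements have a bounded sum. So about $\eta^2$ rounds are cut short. The two counts agree at $\eta=\epsilon^{-1/3}$.

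A Krylov method could need about $\eta$ products for each Newton system, which would cancel the gain. But $\|K\|_F\le\eta$, so at most $\eta^2$ singular values of $K$ exceed one, regardless of the size of the game. In a matrix game, the squared norm of a row of $K$ is at most a constant times $\eta^2$ times the probability of the corresponding action.

About $\eta^2$ actions per player, drawn from the current strategies, therefore capture all the troublesome directions. They span a subgame with about $\eta^4$ entries. When $N\ge\eta^4$, working with this subgame costs no more than one pass over the input.

## 5 Faster running times in normal-form games

The following proposition implements Solve. Its proof is in Appendix A.

**Proposition 5.1** (Sampled linear solver). *Let $K$ be a skew-symmetric matrix of order $d'$, and let $G\ge1$ and $\tau,\beta\in(0,1)$. Assume one of the following:*

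*(a) we are given a distribution $p$ with $K_{ij}^2\le Gp_ip_j$ for all $i,j$;*

*(b) we are given the nonzero entries of $K$, and $\|K\|_F^2\le G$.*

*Given $b$, we can compute $\xi$ with $\|\xi-(I-K)^{-1}b\|_2\le\tau\|b\|_2$ with probability at least $1-\beta$. Up to factors polylogarithmic in $d'$, $G$, $1/\tau$ and $1/\beta$, the costs are as follows.*

- *Case (a) uses $O(1)$ products with $K$, $G^2$ reads of entries of $K$, and $d'+G^2$ further time.*
- *Case (b) takes total time $\mathrm{nnz}(K)+d'+G^2$.*

*In case (a), $O(d')$ words of working memory suffice.*

**Theorem 5.2** (Matrix games). *Let $A\in[-1,1]^{m\times n}$, let $\mathcal X$ and $\mathcal Y$ be simplices, and let $1\le\eta\le\epsilon^{-1/3}$. With high probability, `SN-OMWU` returns an $\epsilon$-equilibrium using*

- *$\tilde O(1/(\eta\epsilon))$ products with $A$ and $A^\top$,*
- *$\tilde O(\eta^3/\epsilon)$ reads of entries of $A$,*
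- *$\tilde O((m+n+\eta^4)/(\eta\epsilon))$ further time, and*
- *$O(m+n)$ words of working memory.*

*For $\eta=\epsilon^{-1/3}$, these are the bounds stated in Section 1.1.*

*Proof.* Here $\Gamma=O(\log(2mn))$. The mean $z(\theta)=(x,y)$ is a pair of softmax vectors, and $J(\theta)$ is block diagonal with blocks $\mathrm{diag}(x)-xx^\top$ and $\mathrm{diag}(y)-yy^\top$.

Take $L$ block diagonal, with columns $\sqrt{x_i}(e_i-x)$ and $\sqrt{y_j}(e_j-y)$, where $e_i$ and $e_j$ are standard basis vectors. Evaluating $z$ or $\|\cdot\|_{\mathcal V}$ takes $O(m+n)$ time, and so does multiplying by $L$ or $L^\top$. A product with $K$ thus needs one product with each of $A$ and $A^\top$.

The diagonal blocks of $K$ are zero. Its entry for row action $i$ and column action $j$ is
$$\frac\lambda2\sqrt{x_iy_j}\,\bigl(A_{ij}-(Ay)_i-(A^\top x)_j+x^\top Ay\bigr).$$
Once $Ay$, $A^\top x$ and $x^\top Ay$ are stored, this entry costs one read of $A$. Its square is at most $4\eta^2x_iy_j$.

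So Proposition 5.1(a) applies with $p=(x,y)/2$, $G=16\eta^2$ and $\tau=1/(8\eta^3)$. Theorems 3.2 and 3.6 complete the proof. ∎

**Corollary 5.3.** *If $A$ is given by its nonzero entries, an $\epsilon$-equilibrium can be found with high probability in time*
$$\tilde O\bigl(N\epsilon^{-2/3}+N^{3/4}\epsilon^{-1}\bigr).$$

*Proof.* After sorting the entries, a product costs $O(N)$ and a read costs $O(\log N)$. The total time is therefore $\tilde O((N+\eta^4)/(\eta\epsilon))$. Take $\eta=\min\{\epsilon^{-1/3},N^{1/4}\}$. ∎

Equivalently, the work of $T$ iterations of regret matching suffices for duality gap $\tilde O(T^{-3/2}+N^{-1/4}T^{-1})$.

For small inputs we use a known result. Interior-point methods find an $\epsilon$-equilibrium of any $A\in[-1,1]^{m\times n}$ with high probability in time $\tilde O((m+n)^{5/2})$ [Cohen et al., 2021; van den Brand et al., 2021; see also Carmon et al., 2024, Table 2].

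**Corollary 5.4.** *For all $A\in[-1,1]^{m\times n}$ and all $\epsilon$, an $\epsilon$-equilibrium can be found with high probability in time $\tilde O(N\epsilon^{-6/7})$.*

*Proof.* If $N\ge\epsilon^{-4/7}$, apply Corollary 5.3. Otherwise $N^{5/2}\le N\epsilon^{-6/7}$, and we use the interior-point method. ∎

**Corollary 5.5.** *An $\epsilon$-equilibrium can be found with high probability in parallel depth $\tilde O(\epsilon^{-2/3})$ and work $\tilde O(N\epsilon^{-2/3}+\epsilon^{-10/3})$.*

*Proof.* Take $\eta=\epsilon^{-1/3}$. Sparse products, softmax evaluations, sorting and sampling have polylogarithmic depth and nearly linear work.

The only long sequential computation within a round is recurrence (3) in Appendix A. It composes $O(G)$ affine maps in dimension $\tilde O(G)$, and these maps can be sampled in advance. A parallel prefix computation evaluates all its iterates in polylogarithmic depth and $\tilde O(G^4)=\tilde O(\epsilon^{-8/3})$ work. There are $\tilde O(\epsilon^{-2/3})$ rounds. ∎

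## 6 Faster running times in zero-sum extensive-form games

Consider a two-player zero-sum game with perfect recall, $N$ nodes and payoffs in $[-1,1]$. We use the sequence form.

Each player has a tree of decision points $j$ and sequences $\sigma$. Decision point $j$ has a parent sequence $p_j$, and action $a$ at $j$ leads to the sequence $ja$. The set $C_\sigma$ contains the decision points whose parent is $\sigma$. We write $\sigma'\preceq\sigma$ if $\sigma'$ lies on the path to $\sigma$.

A reduced pure strategy is a $0/1$ vector $v$ with $v[\varnothing]=1$ and $\sum_av[ja]=v[p_j]$ for all $j$. The payoff matrix $A$ has at most one nonzero entry per leaf, and $|x^\top Ay|\le1$ for all strategies. So the setting of Section 2 applies.

We contract every decision point with a single action, and replace every other one by a balanced tree of binary decision points. This preserves the reduced pure strategies and the payoffs, and leaves $O(N)$ sequences. Let $h\ge1$ bound the number of binary decision points on a path of either player. We may take $h=O(\text{depth}\cdot\log N)$.

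Although $\mathcal V$ may be exponentially large, the covariance has a sparse factor.

**Lemma 6.1.** *Given $\theta$, we can compute $z(\theta)$ in time $O(N)$. In time $O(hN)$, we can compute a matrix $L$ with $LL^\top=J(\theta)$ that has $O(N)$ columns and at most $h$ nonzero entries per row.*

*Proof.* The players are independent under $\mu_\theta$, so it suffices to treat one of them. As in kernelized multiplicative weights [Farina et al., 2022], compute from the bottom up
$$Z_\sigma=e^{\theta[\sigma]}\prod_{j\in C_\sigma}Z_j,\qquad Z_j=Z_{j0}+Z_{j1},\qquad b_j(a)=Z_{ja}/Z_j.$$
Draw independent actions $a_j\sim b_j$, and set $v[\sigma]=\prod_{ja\preceq\sigma}\mathbf 1[a_j=a]$. The probability of a given $v$ is $\prod_{ja:\,v[ja]=1}b_j(a)$, which telescopes to $e^{\langle\theta,v\rangle}/Z_\varnothing$. So $v$ has the required law. Its mean is $q[\sigma]=\prod_{ja\preceq\sigma}b_j(a)$, which takes one top-down pass to compute.

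Now reveal the actions one at a time, with ancestors before descendants. Revealing $a_j$ changes the conditional expectation of $v$ by
$$v[p_j]\,\bigl(\mathbf 1[a_j=1]-b_j(1)\bigr)\,g_j,\qquad\text{where}\qquad g_j[\sigma]=\begin{cases}q[\sigma]/q[j1]&\text{if }j1\preceq\sigma,\\-q[\sigma]/q[j0]&\text{if }j0\preceq\sigma,\\0&\text{otherwise.}\end{cases}$$
Martingale increments are orthogonal, and $v[p_j]$ is independent of $a_j$. Hence
$$\mathrm{Cov}(v)=\sum_jq[p_j]\,b_j(0)\,b_j(1)\,g_jg_j^\top.$$
Take the columns of $L$ to be $\sqrt{q[p_j]b_j(0)b_j(1)}\,g_j$. Row $\sigma$ is nonzero only at decision points on the path to $\sigma$. ∎

**Theorem 6.2** (Extensive-form games). *With high probability, `SN-OMWU` finds an $\epsilon$-equilibrium of any two-player zero-sum perfect-recall game in time*
$$\tilde O\Bigl(\Gamma\bigl(h^2N\epsilon^{-2/3}+(h^2N)^{3/4}\epsilon^{-1}\bigr)\Bigr)\ \le\ \tilde O\Bigl(\Gamma\bigl(h^2N\epsilon^{-2/3}+\epsilon^{-2}\bigr)\Bigr).$$

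*Proof.* Put $W=h^2N$. By Lemma 6.1, each nonzero entry of $S$ contributes to at most $h^2$ entries of $K=\lambda L^\top SL$. So $K$ can be formed explicitly in time $\tilde O(W)$. Fact 2.1(d) gives $\|K\|_F^2\le\eta^2$, and Proposition 5.1(b) implements Solve in time $\tilde O(W+\eta^4)$. Evaluating $\|\cdot\|_{\mathcal V}$ takes two best-response passes per player.

By Theorems 3.2 and 3.6, the total time is $\tilde O(\Gamma(W+\eta^4)/(\eta\epsilon))$. Taking $\eta=\min\{\epsilon^{-1/3},W^{1/4}\}$ gives the first bound. The second follows from $W^{3/4}\epsilon^{-1}=(W\epsilon^{-2/3})^{3/4}(\epsilon^{-2})^{1/4}$. ∎

The bound hides no condition number, and it does not require an equilibrium that reaches every decision point.

## 7 Conclusion and future research

The rate $T^{-1}$ is not the limit for game solvers with nearly linear-time iterations and linear memory. Optimistic multiplicative weights attains $T^{-3/2}$ on large games once its predictions are computed with the help of a sampled subgame. Several questions remain.

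1. Is time $\tilde O(N\epsilon^{-2/3})$ possible when $N<\epsilon^{-4/3}$? Our exponent over all regimes is $6/7$.
2. Is $2/3$ optimal when individual entries may be read? Our number of products matches the known lower bounds, but those bounds allow products only.
3. Can the running time be achieved deterministically?
4. Can the factors $h^2$ and $\Gamma$ in Theorem 6.2 be reduced?
5. Can similar predictions accelerate regret matching and CFR in practice? Our analysis uses real arithmetic and conservative constants, and we have run no experiments.

## A Solving the linear systems

We prove Proposition 5.1. We use the matrix Chernoff bound [Tropp, 2012] in the following form. Let $X_1,\dots,X_k$ be independent positive semidefinite matrices of order $d'$, with $\|X_l\|_2\le r$ and $\sum_l\mathbb EX_l=I$. Then
$$\Pr\Bigl[\bigl\|\textstyle\sum_lX_l-I\bigr\|_2>1/4\Bigr]\le2d'e^{-1/(48r)}.$$

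We may assume $K\ne0$. Put $G'=1+G$ and $P=I+KK^\top=(I-K)(I+K)$. In both cases $\|K\|_F^2\le G$, so $I\preceq P\preceq G'I$.

Let $u^*=P^{-1}b$. Then $(I-K)^{-1}b=(I+K)u^*$ and $\|u^*\|_P\le\|b\|_2$. Also $\|(I+K)u\|_2=\|u\|_P$ for every $u$. It therefore suffices to find $u$ with $\|u-u^*\|_P\le\tau\|u^*\|_P$ and return $(I+K)u$.

**Sampling columns.** In case (b), define $p_j=\|Ke_j\|_2^2/\|K\|_F^2$. In both cases, $\|Ke_j\|_2^2\le Gp_j$.

Draw $k=\lceil48G'\log(4d'/\beta)\rceil$ independent indices $j_1,\dots,j_k$ from $p$, and let $k_j$ count the occurrences of $j$. Let $B$ have one column $\sqrt{k_j/(kp_j)}\,Ke_j$ for each index $j$ that was drawn. Thus $B$ has at most $\min\{k,d'\}$ columns. A product with $B$ or $B^\top$ costs one product with $K$ and $O(d')$ further time.

Apply the Chernoff bound to
$$X_l=\frac1kP^{-1/2}\Bigl(I+\frac{Ke_{j_l}e_{j_l}^\top K^\top}{p_{j_l}}\Bigr)P^{-1/2},$$
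for which $r=G'/k$. With probability at least $1-\beta/2$, the matrix $Q=I+BB^\top$ satisfies
$$\tfrac34P\preceq Q\preceq\tfrac54P.$$
Condition on this event.

**Preconditioned iteration.** Start from $u=0$, and repeat $u\leftarrow u+Q^{-1}s$ with $s=b-Pu$. Each exact step multiplies $\|u-u^*\|_P$ by at most $1/3$.

To apply $Q^{-1}$, let $M=I+B^\top B$. Then $Q^{-1}s=s-Bc^*$, where $Mc^*=B^\top s$. Note that
$$\|c^*\|_M\le\|s\|_2\le\sqrt{G'}\,\|u-u^*\|_P.$$
Suppose that in place of $c^*$ we use a vector $c$ with $\|c-c^*\|_M\le\|c^*\|_M/(6G')$. The additional error is
$$\|B(c-c^*)\|_P\le\sqrt{G'}\,\|c-c^*\|_M\le\tfrac16\|u-u^*\|_P.$$
So each step still halves the error, and $\lceil\log_2(1/\tau)\rceil$ steps suffice. It remains to compute such a $c$.

**Sampling rows.** Let $B_i=B^\top e_i$. We need a distribution $p'$ with $\|B_i\|_2^2\le Gp_i'$ for all $i$.

- In case (a), take $p'=p$. Indeed, $\|B_i\|_2^2=\sum_jk_jK_{ij}^2/(kp_j)\le Gp_i$.
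- In case (b), $\|B\|_F=\|K\|_F$. Take $p_i'=\|B_i\|_2^2/\|B\|_F^2$, which is computable in time $\tilde O(\mathrm{nnz}(K)+d')$.

For $i\sim p'$, put $\hat M=I+B_iB_i^\top/p_i'$. Then $\mathbb E\hat M=M$ and $0\preceq\hat M\preceq G'I$. Hence $\mathbb E\|\hat Mc\|_2^2\le G'\|c\|_M^2$ for every $c$.

To solve a system $Mc^*=g$ approximately, take $\gamma=1/(16G')$, $R=\lceil48G'\rceil$ and $c_0=0$. With independent copies $\hat M_l$ of $\hat M$, run
$$c_{l+1}=c_l-\gamma(\hat M_lc_l-g),\qquad0\le l<R.\tag{3}$$
Write $f_l=c_l-c^*$, so that $\hat M_lc_l-g=\hat M_lf_l+(\hat M_l-M)c^*$. Expanding the square gives
$$\begin{aligned}\mathbb E\|f_{l+1}\|_2^2&\le\mathbb E\|f_l\|_2^2-2\gamma\,\mathbb E\|f_l\|_M^2+2\gamma^2G'\bigl(\mathbb E\|f_l\|_M^2+\|c^*\|_M^2\bigr)\\&=\mathbb E\|f_l\|_2^2-\tfrac{15}8\gamma\,\mathbb E\|f_l\|_M^2+\tfrac18\gamma\|c^*\|_M^2.\end{aligned}$$
Sum over $l$, using $\|f_0\|_2\le\|c^*\|_M$ and $\gamma R\ge3$. By convexity, the average $\bar c=\frac1R\sum_{l<R}c_l$ satisfies
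$$\mathbb E\|\bar c-c^*\|_M^2\le\Bigl(\frac8{45}+\frac1{15}\Bigr)\|c^*\|_M^2\le\frac14\|c^*\|_M^2.$$

Now compute the residual $g-M\bar c$ exactly, solve for a correction in the same way, and repeat. After $\ell$ passes, the expected squared error is at most $4^{-\ell}\|c^*\|_M^2$. By Markov's inequality, $\ell=O(\log(G'\log(2/\tau)/\beta))$ passes give the required accuracy with failure probability at most $\beta/(2\lceil\log_2(1/\tau)\rceil)$. A union bound over the preconditioned steps, together with the Chernoff event, gives total failure probability at most $\beta$.

**Cost.** One step of (3) draws one index, reads at most $k$ entries of $K$, and does $O(k)$ arithmetic. One pass thus uses $O(Gk)=\tilde O(G^2)$ reads, $\tilde O(d'+G^2)$ further time and $O(1)$ products with $K$. The number of passes is polylogarithmic.

In case (b), a product costs $O(\mathrm{nnz}(K)+d')$, and a read takes logarithmic time after sorting. In case (a), entries are read when needed, so only a constant number of vectors of length at most $d'$ are stored. ∎

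## B Further omitted proofs

*Proof of Fact 2.1.* Write $\mu=\mu_\theta$ and $\mu'=\mu_{\theta'}$.

(a) By Cauchy–Schwarz, $\|\mu-\mu'\|_1\le\|\sqrt\mu+\sqrt{\mu'}\|_2\,\mathsf H(\theta,\theta')\le2\mathsf H(\theta,\theta')$. This gives the first claim. For the second, take $a=S^\top v$ with $v\in\mathcal V$, which has $\|a\|_{\mathcal V}\le1$.

(b) Since $\log s\le s-1$,
$$\mathrm{KL}(\mu\|\mu')=-2\,\mathbb E_\mu\log\sqrt{\mu'/\mu}\ \ge\ 2-2\sum_v\sqrt{\mu(v)\mu'(v)}=\mathsf H(\theta,\theta')^2.$$
Along the segment $\theta_s=\theta+s(\theta'-\theta)$, the derivative of $\sqrt{\mu_{\theta_s}}$ has Euclidean norm $\frac12\|\theta'-\theta\|_{J(\theta_s)}\le\frac12\|\theta'-\theta\|_{\mathcal V}$. Integrating over $s\in[0,1]$ gives the second claim.

(c) We have $|\Psi(\theta)-\Psi(\theta')|\le r$, so $e^{-2r}\le\mu/\mu'\le e^{2r}$ pointwise. The claim follows from $\mathrm{Var}\,f=\min_c\mathbb E(f-c)^2$.

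(d) For $v\in\mathcal V$, we have $\|L^\top S^\top v\|_2^2=\mathrm{Var}_{v'\sim\mu}\langle v,Sv'\rangle\le1$. Cauchy–Schwarz gives the first claim. For the second, let $v,v'$ be independent with law $\mu$, and let $z=z(\theta)$. Then
$$\|L^\top SL\|_F^2=\mathbb E\langle v-z,S(v'-z)\rangle^2\le\mathbb E\langle v-z,Sv'\rangle^2\le\mathbb E\langle v,Sv'\rangle^2\le1,$$
because centering in either variable cannot increase a second moment. ∎
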